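\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}

\title[Ramification on a general curve]{Caterpillars of loops and the ramification of functions on a general curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A classical count of parameters shows that a rational function on a general curve of genus $g\ge 2$ has at least $3g$ branch points. We prove that in large genus this is the only restriction on its ramification: any $n\ge 3g$ non-trivial partitions of $d$ that satisfy the Riemann--Hurwitz formula are the profiles of a function on the general curve. More generally, there is an absolute constant $N$ such that, for $g\ge 6$, $n\ge N$ and $d\ne 4$, the curves carrying a function with prescribed profiles form a locus of the expected dimension $\min(n-3,3g-3)$ in $\cM_g$. The proof constructs a tropical cover of a tree whose edge-length matrix has full rank. Its source is assembled from caterpillars of loops, which in the main case are glued along three-point covers of prime degree.
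\end{abstract}

\maketitle

\section*{Introduction}

This paper determines the possible ramification of a rational function on a general complex curve of large genus. For a partition $\mu$ of $d$ with $\ell(\mu)$ parts, put $v(\mu)=d-\ell(\mu)$. A \emph{branch datum} of degree $d$ and genus $g$ is a list $\cD=(\mu_1,\dots,\mu_n)$ of partitions of $d$ with $v(\mu_i)\ge1$ and
\begin{equation}\label{eq:RH}
v(\mu_1)+\dots+v(\mu_n)=2d+2g-2 .
\end{equation}
For $g\ge2$, let $\cM_g(\cD)\subseteq\cM_g$ be the locus of curves admitting a map to $\PP^1$ with exactly $n$ branch points and with ramification profiles $\mu_1,\dots,\mu_n$. It is the image of a Hurwitz space, so it is constructible. The branch points determine a cover up to finitely many choices, and therefore
\begin{equation}\label{eq:upper}
\dim\cM_g(\cD)\le\min(n-3,\,3g-3).
\end{equation}
In particular, a function on a general curve has $n\ge3g$ branch points.

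For simple branching the condition $n\ge3g$ reads $d\ge g/2+1$, and it is sufficient by Brill--Noether theory. For arbitrary branching it has mostly served as an obstruction. Zariski \cite{Zar26} deduced from it that a general curve of genus $g>6$ has no function with solvable monodromy. Guralnick, Magaard and Shareshian \cite{GM98,GS07} deduced that for $g\ge4$ an indecomposable function on a general curve has alternating or symmetric monodromy. The converse question, which types of covers do occur, is the problem of \emph{full moduli dimension} \cite{MV04}. To our knowledge it has been answered only for special profiles. We show that, once there are enough branch points, the count \eqref{eq:upper} is exact for all profiles.

\begin{mainthm}\label{thm:main}
There is an absolute constant $N$ with the following property. If $\cD$ is a branch datum of genus $g\ge6$ and degree $d\ne4$ with $n\ge N$ branch points, then $\cM_g(\cD)$ is non-empty and
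\[
\dim\cM_g(\cD)=\min(n-3,\,3g-3).
\]
\end{mainthm}

The constant $N$ does not depend on $d$, on $g$, or on the profiles. This gives the complete list of ramification types on a general curve of large genus.

\begin{maincor}\label{cor:general}
Let $g\ge N/3$, and let $X$ be a very general curve of genus $g$. A branch datum of genus $g$ is the datum of a map $X\to\PP^1$ if and only if it has at least $3g$ branch points.
\end{maincor}

For example, ask for a function whose zeros all have order $2$, whose poles all have order $3$, which takes the value $1$ only to order $5$, and whose other branch points are simple. Its degree is $30s$ for some $s$, and then $n=s+2g+1$. So on a very general curve of large genus such a function exists exactly when $s\ge g-1$.

Some hypotheses are needed in Theorem~\ref{thm:main}. No cover has the degree-$4$ datum $([2,2],\dots,[2,2],[3,1])$ \cite{EKS84}, and in genus $0$ there are non-realizable data with arbitrarily many branch points \cite{PP06}. One also has to allow all components of the Hurwitz space: composing a fixed cover with a varying rational function gives families with constant source. We do not settle the cases $n<N$ or $g\le5$. Our $N$ is large, and it depends on the threshold in a three-primes theorem.

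\subsection*{Proof idea}
Vargas \cite{Var26} studies the Hurwitz problem of degree $g/2+1$ through tropical morphisms to trees whose edge-length matrix has full rank, and solves it on caterpillars of loops, where that matrix is diagonal. We take these two ideas to arbitrary profiles. In \cite{Var26} the result is carried from caterpillars to all metric graphs by wall crossing. Here the irreducibility of $\cM_g$ plays that role, and the work lies in finding one morphism of full rank.
\begin{enumerate}
\item \textbf{Full rank gives moduli.} The edge-length matrix of a tropical cover has $n-3$ columns. If it is injective, then the smoothings of the cover vary in $n-3$ moduli.
\item \textbf{Caterpillars of loops.} Three profiles combine into a loop on a bridge. Such pieces can be strung along a path as long as their total weight stays below $d$. One partition of $d$ emerges at the end of the path.
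\item \textbf{A core of prime degree.} Typically the profiles fit into three caterpillars. A three-point cover with the three resulting partitions need not exist. We write $d$ as a sum of three or four primes, and extend each caterpillar by a \emph{comb} that splits its partition accordingly without losing rank. The prime-degree theorem of Song, Wen and Zhang \cite{SWZ26} then supplies covers that join the combs.
\item \textbf{The remaining data.} If there is too much branching, or if one profile has very few parts, then the core is instead a cover with an almost full cycle, or it is built from a weighted plane tree.
\end{enumerate}

\subsection*{Organization of the paper}
Section~\ref{sec:background} collects facts on three-point covers. Section~\ref{sec:tropical} relates the edge-length matrix to moduli. Section~\ref{sec:caterpillars} builds caterpillars and combs. Section~\ref{sec:proofs} deduces the main results from the existence of a full-rank tropical cover, and Section~\ref{sec:constructions} contains the casework that constructs it.

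\subsection*{Related work}
The closest earlier result is due to Magaard and V\"olklein \cite{MV04}. By coalescing branch points they prove that $n\ge3g$ suffices for $g\ge3$ when all profiles are $3$-cycles, and when all are double transpositions. Covers with odd ramification are also studied in \cite{FKK01,AP05}, and are counted in \cite{FMNP21}. Lian \cite{Lia23} counts pencils on a general curve with moving ramification points, a setting in which each branch point has a single ramification point above it. Our grouping of branch points in threes is a tropical form of the degenerations to elliptic tails in \cite{FMNP21,Lia23}. Edge-length matrices and their ranks come from \cite{CD18,DV21,Var26}, and the tropical covers we use are those of \cite{CMR16}.

The Hurwitz existence problem asks only whether $\cM_g(\cD)$ is non-empty; see \cite{PP06} for a survey and \cite{CKT26,LSXYZ26,SWZ26} for recent work. We use existence results from \cite{EKS84,PZ14,SWZ26,Zan95} for certain three-point covers, which have no moduli. We do not assume that $\cD$ itself is realizable.

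\section{Partitions and three-point covers}\label{sec:background}

\subsection{Notation}
We call $v(\alpha)$ the \emph{branching} of the partition $\alpha$. Equal parts are regarded as distinct objects. The parts of $\alpha$ that exceed $1$ number at most $v(\alpha)$, and their sum is at most $2v(\alpha)$. For a finite multiset $U$ of numbers, $|U|$ is its cardinality and $\Sigma U$ is its sum.

A triple $(\alpha,\beta,\gamma)$ of partitions of $e$, possibly trivial, is \emph{compatible} if
\[
v(\alpha)+v(\beta)+v(\gamma)=2e+2h-2
\]
for an integer $h\ge0$, called its \emph{genus}. It is \emph{realizable} if it is the triple of profiles over $0,1,\infty$ of a connected cover of $\PP^1$ that is unramified elsewhere. A connected bicoloured plane graph with $e$ edges realizes the genus-$0$ triple formed by its black degrees, its white degrees and its face degrees. Here the degree of a face is half the length of its boundary walk. For instance, a star realizes the \emph{cylinder} $([e],[1^e],[e])$.

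\subsection{Results from the literature}

\begin{thm}[{\cite[Propositions 5.2 and 5.3]{EKS84}}]\label{thm:EKS}
Every compatible triple $(\alpha,\beta,[e])$ is realizable. A compatible triple $(\alpha,\beta,[e-1,1])$ is realizable unless $\alpha=\beta=[2^{e/2}]$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{SWZ26}}]\label{thm:prime}
Every compatible triple of non-trivial partitions of a prime number is realizable.
\end{thm}

\begin{thm}[{\cite{Zan95}, \cite[Section 3]{PZ14}}]\label{thm:weighted}
Let $\alpha,\beta$ be partitions of $S$, and let $\delta$ be the greatest common divisor of all their parts. If $\ell(\alpha)+\ell(\beta)\le S/\delta+1$, then there is a bicoloured tree with positive integer edge weights whose weighted black and white degrees are $\alpha$ and $\beta$.
\end{thm}

\begin{lm}\label{lm:primes}
There is $d_0\ge30$ such that every $d\ge d_0$ is a sum of $r\in\{3,4\}$ odd primes, each at least $d/5$.
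\end{lm}

\begin{proof}
By \cite{MMS17}, every large odd $d'$ is a sum of three primes that differ from $d'/3$ by at most $(d')^{3/5}$. If $d$ is odd, take $d'=d$. If $d$ is even, take $d'=d-p$ for a prime $p\in[d/5,d/4]$.
\end{proof}

\subsection{Three constructions}
The first two lemmas are variants of the product lemmas in \cite[Section 4]{EKS84}.

\begin{lm}[at most two parts]\label{lm:two}
Let $d\ge3$, and let $\alpha,\beta$ be partitions of $d$ with $v(\alpha)+v(\beta)\ge d-1$. Then there is a realizable triple $(\alpha,\beta,\gamma)$ with $\ell(\gamma)\le2$. Unless $\alpha=\beta=[2^{d/2}]$, we may take $\gamma=[d]$ or $\gamma=[d-1,1]$.
\end{lm}

\begin{proof}
One of $[d]$ and $[d-1,1]$ makes the total branching even. The total is then at least $2d-2$, so Theorem~\ref{thm:EKS} applies. For the exceptional pair, a plane cycle with $d$ edges gives $\gamma=[d/2,d/2]$.
\end{proof}

\begin{lm}[forests]\label{lm:forest}
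Let $\alpha,\beta$ be partitions of $e$ with $v(\alpha)+v(\beta)\le e-1$. Fix a part $y$ of $\beta$ and a set $X$ of at most $\min(2,y)$ parts of $\alpha$. Then there is a bicoloured forest with black degrees $\alpha$ and white degrees $\beta$ in which $y$ and the elements of $X$ lie in one tree.
\end{lm}

\begin{proof}
A \emph{switch} of two edges exchanges their white ends. It preserves all degrees. Take a bicoloured multigraph with the given degrees and with as few components as possible. It has $e$ edges and at least $e+1$ vertices. If it had a cycle, it would be disconnected, and switching an edge of the cycle with an edge of another component would lower the number of components. So it is a forest.

Switching edges of two different trees gives a forest again. If $x\in X$ is not in the tree of $y$, switch an edge at $x$ with an edge at $y$; this makes $x$ and $y$ adjacent. When treating the second element of $X$, use an edge at $y$ that is not on the path from $y$ to the first.
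\end{proof}

\begin{lm}[small faces]\label{lm:faces}
Let $\lambda,\kappa,\beta$ be partitions of $d$ with $a=v(\kappa)\ge1$ and $\ell(\lambda)+\ell(\beta)=a+2$. Suppose that all parts of $\beta$ but one are at most $M$, where $M$ is a positive integer with $4aM\le d$. Then $(\lambda,\kappa,\beta)$ is realizable.
\end{lm}

\begin{proof}
Let $\kappa'$ consist of the $q$ parts of $\kappa$ that exceed $1$. Their sum is $S=a+q\le2a$. Write $\ell=\ell(\lambda)$, so that $\ell\le a+1\le S$. Choose integers $u_i$ with
\[
1\le u_i\le\lceil\lambda_i/M\rceil,\qquad u_1+\dots+u_\ell=S,
\]
and with $u_i=1$ for a smallest part $\lambda_i$ if $\ell\ge2$. This is possible because the other parts of $\lambda$ have sum at least $d/2$, and $d/(2M)\ge S$.

There is a weighted plane tree with black degrees $(u_i)$ and white degrees $\kappa'$. For $\ell=1$ it is a star. For $\ell\ge2$ it is given by Theorem~\ref{thm:weighted}, since $\delta=1$ and $\ell+q\le S+1$. Replace each edge of weight $w$ by $w$ parallel edges. This creates $S-(\ell+q-1)=\ell(\beta)-1$ digons, of which at most $u_i-1$ meet the $i$-th black vertex.

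Match the digons with the parts of $\beta$ other than the exceptional one. Inside the digon of a part $s$, attach $s-1$ white leaves to its black vertex, so that this face has degree $s$. The $i$-th black vertex now has degree at most $1+(u_i-1)M\le\lambda_i$. Raise its degree to $\lambda_i$ by attaching white leaves in the outer face. The resulting plane graph has $d$ edges and realizes $(\lambda,\kappa,\beta)$.
\end{proof}

\section{Tropical covers and their moduli}\label{sec:tropical}

From now on $\cD=(\mu_1,\dots,\mu_n)$ is a branch datum of degree $d$ and genus $g\ge2$. We call $1,\dots,n$ the \emph{labels} and write $v_i=v(\mu_i)$. Graphs may have legs, that is, edges with one free end.

\subsection{The edge-length matrix}

\begin{de}[tropical cover]
Let $T$ be a trivalent tree whose legs are indexed by the labels. A \emph{tropical cover} of $\cD$ is a map $\varphi\colon G\to T$ from a connected graph, sending vertices to vertices, bounded edges to bounded edges and legs to legs. Each edge or leg $e$ of $G$ carries a positive integer \emph{index} $m(e)$, subject to two conditions.
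\begin{enumerate}
\item[(a)] At each vertex $A$ of $G$, the indices above the three edges at $\varphi(A)$ form a realizable triple. Its genus is called the genus of $A$.
\item[(b)] The indices above the $i$-th leg of $T$ form the partition $\mu_i$.
\end{enumerate}
Some legs of $G$ may be \emph{marked}.
\end{de}

The \emph{stable model} $H(\varphi)$ is obtained from $G$ in three steps. Delete the unmarked legs; repeatedly delete genus-$0$ vertices of valency one together with their edges; and suppress the genus-$0$ vertices of valency two. A bounded edge $h$ of $H(\varphi)$ is then a path in $G$. As in \cite{DV21,Var26}, the \emph{edge-length matrix} $A_\varphi$ has a row for each such $h$, a column for each bounded edge $t$ of $T$, and entries
\[
a_{ht}=\sum_{e\in h,\ \varphi(e)=t}\frac1{m(e)}.
\]
We say that $\varphi$ has \emph{full rank} if $A_\varphi$ is injective, that is, of rank $n-3$.

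\subsection{From full rank to moduli}
The next statement is a local form of the correspondence between admissible covers \cite{HM82} and tropical covers \cite{CMR16}.

\begin{prop}\label{prop:moduli}
If $\cD$ has a full-rank tropical cover with $k$ marked legs, then $\cM_g(\cD)$ is non-empty and has dimension at least $n-3-k$.
\end{prop}

\begin{proof}
Take a three-pointed copy of $\PP^1$ for each vertex of $T$, and a cover of it realizing the triple of each vertex of $G$ above. A bounded edge $t$ of $T$ corresponds to two points, at which we choose coordinates $z_t,w_t$. At the two points corresponding to an edge $e$ above $t$, choose coordinates $x_e,y_e$ with $z_t=x_e^{m(e)}$ and $w_t=y_e^{m(e)}$. Put $L=d!$. For $s=(s_t)$ in a small polydisc of dimension $n-3$, glue by
\[
z_tw_t=s_t^{L},\qquad x_ey_e=s_t^{L/m(e)}.
\]
This gives a holomorphic family of maps $X_s\to Y_s$ of connected nodal curves, and the marked legs give $k$ sections. If no $s_t$ vanishes, then $X_s\to Y_s\cong\PP^1$ is a smooth cover with datum $\cD$.

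Stabilize the family of pointed curves $X_s$; see \cite[Chapters X and XI]{ACG11}. The central fibre has dual graph $H(\varphi)$. After shrinking the polydisc we get a holomorphic map $\Phi$ to the Kuranishi space of this fibre, on which each node $h$ has a smoothing coordinate $u_h$. The function $u_h\circ\Phi$ vanishes only on coordinate hyperplanes, so it is a unit times a monomial.

To find the monomial, restrict to an arc $s_t=\tau^{c_t}$ with positive integers $c_t$. The node $e$ then has equation $x_ey_e=\tau^{Lc_t/m(e)}$, and contracting a chain of rational curves adds these exponents. Hence
\[
u_h\circ\Phi=(\text{unit})\cdot\prod_t s_t^{La_{ht}}.
\]
The matrix with entries $s_t\,\partial\log(u_h\circ\Phi)/\partial s_t$ therefore tends to $LA_\varphi$ as $s\to0$. So $\Phi$ has rank $n-3$ at some point where no $s_t$ vanishes. The Kuranishi space maps to $\overline{\cM}_{g,k}$ with finite fibres, and the fibres of $\cM_{g,k}\to\cM_g$ have dimension $k$. The claim follows.
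\end{proof}

\section{Caterpillars of loops}\label{sec:caterpillars}

\subsection{Branches}
We build tropical covers from the legs inwards. The partial covers that arise are called \emph{branches}. Each has a free end, the \emph{root}, and the legs above the root are its \emph{outputs}.

The \emph{bare} branch on the label $i$ has no vertices. Its target is a single leg, the root, and it has one output for each part of $\mu_i$. One of these outputs may be marked.

Two branches on disjoint sets of labels, with output partitions $\alpha$ and $\beta$, are \emph{merged} as follows. Choose realizable triples $(\alpha_s,\beta_s,\gamma_s)$ such that $\alpha$ is the union of the $\alpha_s$ and $\beta$ is the union of the $\beta_s$. Let the two roots end at a new target vertex, whose third edge is the new root. Above it place one vertex for each triple. The old outputs become the \emph{inputs} of these vertices, and the parts of the $\gamma_s$ give the new outputs.

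Three branches that together use each label once are \emph{closed up} in the same way, except that the $\gamma_s$ must now form the output partition of the third branch. The new vertices are called the \emph{core}.

Write $v(B)$ for the branching of the output partition of a branch $B$. The total branching of a realizable triple is even, so
\begin{equation}\label{eq:parity}
v(B)\equiv\sum_{i\text{ a label of }B}v_i\pmod 2 .
\end{equation}

We keep track of the stable model during the construction. An output of a bare branch is \emph{live} if it is marked. A vertex created in a merge is \emph{idle} if it has genus $0$, no live input and exactly one output; otherwise it is \emph{active}. The outputs of active vertices are live, and those of idle vertices are not. A vertex is \emph{stable} if it has positive genus or at least three live edges, legs included.

By induction, an edge that is not live is an unmarked leg, or cuts off a tree of genus-$0$ vertices with no marked leg. An active vertex that is not stable has exactly two live edges. So, if all core vertices are stable, the stable model is obtained by keeping the live edges and suppressing the unstable vertices on them.

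A branch that is not bare has its own edge-length matrix. To define it, regard the root as a bounded edge, and let each live output end at a stable vertex.

\begin{de}
A branch is \emph{good} if it is bare, or if its active vertices and live edges form a non-empty connected graph and its edge-length matrix is injective. A good branch is \emph{pointed} if it has exactly one live output and this output has index at least $2$. A good branch is \emph{saturated} if it is not bare and has at most two outputs, all of them live.
\end{de}

\begin{lm}[gluing]\label{lm:glue}
\leavevmode
\begin{enumerate}
\item Suppose that two good branches are merged, that exactly one new vertex is active, and that this vertex is stable. Then the result is good.
\item Suppose that three good branches are closed up, that all core vertices are stable, and that one of the branches has a live output at every core vertex. Then the result is a full-rank tropical cover.
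\end{enumerate}
\end{lm}

\begin{proof}
In both situations the old live outputs end at stable vertices. So the new edge-length matrix is block diagonal, with the old matrices as blocks. In (1) there is one further block, a non-zero column belonging to the new root. This proves injectivity.

Following outputs from any vertex of a branch leads to the root, and from an active vertex it uses only live edges. In (1) all live inputs end at the active vertex, which gives connectivity. In (2) every vertex is joined to the core, and the core vertices are joined to one another through the given branch.
\end{proof}

\subsection{Loops and caterpillars}

\begin{lm}\label{lm:loop}
\leavevmode
\begin{enumerate}
\item If $v_i+v_j\le d$, then the unmarked bare branches on $i$ and $j$ merge into a good branch $B$ with exactly two live outputs and $v(B)=v_i+v_j-2$. We call it a \emph{fork}.
\item Let $B$ and $B'$ both be pointed, or let $B$ be a fork and $B'$ be pointed or bare. If $v(B)+v(B')\le d-1$, then they merge into a pointed branch with branching $v(B)+v(B')$.
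\end{enumerate}
\end{lm}

\begin{proof}
(1) Choose parts $x\ge2$ of $\mu_i$ and $y\ge2$ of $\mu_j$, and lower both by one. We get partitions of $d-1$ with total branching at most $d-2$. By Lemma~\ref{lm:forest} they are the degrees of a forest with $x$ and $y$ in one tree. Add an edge $xy$, and embed each component in the plane. One component has two faces and gives the only active vertex. The other components are trees and give idle vertices. There are $\ell(\mu_i)+\ell(\mu_j)-d+2$ outputs, as claimed. The edge-length matrix is a single positive number.

(2) Apply Lemma~\ref{lm:forest} with $X$ the live outputs of $B$. For $y$ take the live output of $B'$ if $B'$ is pointed, and any part exceeding $1$ otherwise. Each tree gives a vertex with one output. Only the tree containing $y$ is active. It has at least three live edges, and its output has index at least $y\ge2$. Now use Lemma~\ref{lm:glue}(1) and count the trees.
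\end{proof}

\begin{de}[blocks]
A \emph{block} is a set $I$ of one, three or five labels. Its \emph{weight} is
\[
w(I)=\sum_{i\in I}v_i-(|I|-1).
\]
The weight $w(\mathcal S)$ of a set $\mathcal S$ of disjoint blocks is the sum of their weights.
\end{de}

Note that $w(I)\ge v_i$ for every $i\in I$.

\begin{prop}[caterpillars]\label{prop:caterpillar}
Let $d\ge3$, and let $\mathcal S$ be a non-empty set of disjoint blocks.
\begin{enumerate}
\item If $w(\mathcal S)\le d-1$, then there is a pointed branch $B$ on the labels of $\mathcal S$ with $v(B)=w(\mathcal S)$. It has one marked leg for each block of size one. We call it the \emph{caterpillar} of $\mathcal S$.
\item If $w(\mathcal S)\ge d$ and no block has size one, then there is a saturated branch without marked legs on some of the labels of $\mathcal S$.
\end{enumerate}
\end{prop}

\begin{proof}
For a block of size one, take the bare branch and mark a leg of index at least $2$. For a larger block, start from the unmarked bare branch on one of its labels. Group the other labels in pairs, make a fork from each pair, and merge the forks in one at a time. Finally merge the branches of the blocks one after another. Every step is an instance of Lemma~\ref{lm:loop}.

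Each merge in part (2) of that lemma is to produce branching at most $w(\mathcal S)$, and each fork is to produce branching at most $w(\mathcal S)-1$. So all steps are allowed if $w(\mathcal S)\le d-1$. This proves (1).

If $w(\mathcal S)\ge d$, then some step is not allowed, because a partition of $d$ has branching at most $d-1$. Consider the first such step, with input partitions $\alpha$ and $\beta$. Either $v(\alpha)+v(\beta)\ge d+1$, or $v(\alpha)+v(\beta)\ge d$ and there is a live input. Merge instead along the single triple $(\alpha,\beta,\gamma)$ of Lemma~\ref{lm:two}, and stop. If this triple has genus $0$, then $v(\alpha)+v(\beta)=d-2+\ell(\gamma)$. This forces $\ell(\gamma)=2$ and a live input. So the new vertex is stable in every case, and Lemma~\ref{lm:glue}(1) gives a saturated branch.
\end{proof}

\begin{ex}
For a block of three simple profiles, the live edges form a loop made of two edges of index $1$, followed by a bridge of index $2$. This is the lollipop of \cite{Var26}. A set of such blocks gives one end of a caterpillar of loops.
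\end{ex}

\subsection{Absorbing parts}
The next two lemmas let us prescribe the output of a branch.

\begin{lm}[absorption]\label{lm:absorb}
Let $B$ and $B'$ be pointed, and put $F=v(B')$. Let $J$ be a set of non-live outputs of $B$ with $|J|\le F$ and $|J|\equiv F\pmod2$. Let $x$ be the sum of $\Sigma J$ and the index of the live output of $B$. If $x\ge2F$, then $B$ and $B'$ merge into a pointed branch whose live output has index $x$, and whose other outputs are the non-live outputs of $B$ outside $J$.
\end{lm}

\begin{proof}
Let $\alpha'$ consist of $J$ and the live output of $B$. Let $\beta'$ consist of the outputs of $B'$ of index at least $2$, padded with ones to a partition of $x$. This is possible since $x\ge 2F$, and $\beta'$ contains the live output of $B'$. The triple $(\alpha',\beta',[x])$ has total branching $2x-2+F-|J|$. So it is compatible, and it is realizable by Theorem~\ref{thm:EKS}. Its vertex has three live edges. Pass the remaining outputs of $B$ through cylinders, which use up the remaining ones of $B'$, and apply Lemma~\ref{lm:glue}(1).
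\end{proof}

\begin{lm}[combs]\label{lm:comb}
Let $B$ be pointed, with live output of index $x$. Let $r\ge2$, and take $2r-2$ further labels, called \emph{helpers}, of total branching $\eta$. Let $J$ be a set of $\eta-r+1$ non-live outputs of $B$. Let $z_1,\dots,z_r$ be positive integers with
\[
z_1+\dots+z_r=x+\Sigma J,\qquad z_1+\dots+z_{r-1}\le x-\eta .
\]
Then $B$ and the unmarked bare branches of the helpers merge into a good branch whose live outputs have indices $z_1,\dots,z_r$, and whose other outputs are the non-live outputs of $B$ outside $J$.
\end{lm}

\begin{proof}
We merge in the helpers one at a time, alternating two moves. Both act on a live output called the \emph{spine}, which at first is the live output of $B$. Let $\sigma$ be the current index of the spine. Let the current helper have branching $a$, and let $q\le a$ be the number of its parts that exceed $1$.

\emph{Stretch.} Suppose that $\sigma\ge q$. Join a black centre by single edges to $q$ white vertices, one for each of these parts. To reach their prescribed degrees the white vertices need $a$ more edges. Join these to $a$ new black vertices, one for each of $a$ unused elements of $J$. Attach white leaves until the centre has degree $\sigma$ and the new black vertices have the degrees given by $J$. This plane tree has one face. Its output is the new spine, whose index is strictly larger than $\sigma$.

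\emph{Cut of size $z$.} Suppose that $\sigma\ge q+z$. Proceed as before, but double one edge at the centre, so that only $a-1$ elements of $J$ are used. Put $z-1$ of the leaves at the centre inside the digon, and everything else outside. There are two faces. The inner face gives an output of index $z$, called a \emph{tooth}, and the outer face gives the new spine.

In both moves all other outputs, including earlier teeth, pass through cylinders.

For $i=1,\dots,r-1$, perform a cut of size $z_i$ and then a stretch. This uses exactly $\eta-r+1$ elements of $J$. Before the $i$-th cut the spine has index at least $x-z_1-\dots-z_{i-1}\ge z_i+\eta$, and after it the spine has index at least $\eta$. So all moves are allowed. The final spine has index $z_r$, and the live edges form a connected graph.

Among the new vertices, exactly those of the cuts are stable. So the edge-length matrix consists of the matrix of $B$ and one new block. Let $y_i$ and $y_i'$ be the lengths of the target edges that follow the $i$-th cut and the $i$-th stretch. Let $\sigma_i<\sigma_i'$ be the indices of the spine above these edges. The rows of the new block are
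\[
\frac1{z_i}\sum_{j\ge i}(y_j+y_j')\qquad\text{and}\qquad\frac{y_i}{\sigma_i}+\frac{y_i'}{\sigma_i'}\qquad(1\le i\le r-1).
\]
If the rows of the first kind vanish, then $y_i+y_i'=0$ for all $i$. If those of the second kind vanish too, then $y_i=y_i'=0$ because $\sigma_i\ne\sigma_i'$. So the block is injective.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We fix the constants
\[
R=144,\qquad D=11R,\qquad C=D+4,\qquad K=10^6,\qquad N=\max(4K,\,9d_0+10),
\]
where $d_0$ comes from Lemma~\ref{lm:primes}. The following result is proved in Section~\ref{sec:constructions}.

\begin{thm}\label{thm:tropical}
If $g\ge6$, $n\ge N$ and $d\notin\{2,4\}$, then $\cD$ has a full-rank tropical cover with exactly $\max(0,n-3g)$ marked legs.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $d=2$, then $\cM_g(\cD)$ is the hyperelliptic locus, which has dimension $2g-1=n-3$. Otherwise Theorem~\ref{thm:tropical} and Proposition~\ref{prop:moduli} give
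\[
\dim\cM_g(\cD)\ge n-3-\max(0,n-3g)=\min(n-3,\,3g-3).
\]
The opposite inequality is \eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:general}]
If $n<3g$, then $\cM_g(\cD)$ lies in a proper closed subvariety of $\cM_g$ by \eqref{eq:upper}. If $n\ge3g$, then $n\ge N$, and \eqref{eq:RH} gives $d\ge g/2+1>4$. By Theorem~\ref{thm:main} the constructible set $\cM_g(\cD)$ has dimension $3g-3$. Since $\cM_g$ is irreducible, this set contains a dense open subset. There are only countably many data, so the claim follows.
\end{proof}

\section{Constructions: closing up the caterpillars}\label{sec:constructions}

In this section we prove Theorem~\ref{thm:tropical}.

\subsection{Setup}
Order the labels so that $v_1\ge\dots\ge v_n$, and put $b=v_{K+1}$. Call $\cD$ \emph{balanced} if $v_1\le d-Cb$. We divide the labels into blocks of the following sizes.
\begin{itemize}
\item If $n\ge3g$, take $g$ blocks of size three and $n-3g$ blocks of size one.
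\item If $n<3g$, take $j$ blocks of size five, where $j\in\{0,1,2\}$ and $2j\equiv n\pmod3$, and $(n-5j)/3$ blocks of size three.
\end{itemize}
There are $P\ge(n-4)/3$ blocks, and at least six of them have size three. By \eqref{eq:RH} their total weight is
\begin{equation}\label{eq:W}
W=2d-2+2\varepsilon,\qquad\text{where }\varepsilon=\max(0,\,g-\lceil n/3\rceil).
\end{equation}
Since $P\ge K+3R+6$, we can arrange the following.
\begin{itemize}
\item The labels $1,\dots,K+1$ lie in distinct blocks.
\item If $\cD$ is balanced, then the last $18$ labels, taken in consecutive triples, form six blocks.
\item If $\cD$ is not balanced, then the block containing the label $1$ has size three.
\end{itemize}

Call $\cD$ \emph{heavy} if there are two disjoint sets of blocks, each of weight at least $d$, that together omit at least one block.

\subsection{Heavy data}
Suppose that $\cD$ is heavy. Then $W\ge2d$, so $n<3g$ by \eqref{eq:W}, and no block has size one. Proposition~\ref{prop:caterpillar}(2) gives two saturated branches $B$ and $B'$ that leave at least three labels unused.

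Since $d\notin\{2,4\}$, a partition of $d$ with at most two parts is not $[2^{d/2}]$. Merge the unused labels into $B$ one at a time, keeping one label back. If $\alpha$ is the current output and $\mu_i$ is the next profile, use a triple $(\alpha,\mu_i,\gamma)$ from Lemma~\ref{lm:two} with $\gamma=[d]$ or $\gamma=[d-1,1]$. If this triple has genus $0$, then
\begin{equation}\label{eq:stable}
\ell(\alpha)+\ell(\gamma)=v_i+2\ge3 .
\end{equation}
So the new vertex is stable, and the branch stays saturated.

At the end the output $\alpha$ is $[d]$ or $[d-1,1]$. Let $\gamma$ now be the output of $B'$, and let $i$ be the last label. The total branching of $(\alpha,\mu_i,\gamma)$ is at least $2d-3$, and it is even by \eqref{eq:RH} and \eqref{eq:parity}. So this triple is compatible. It is realizable by Theorem~\ref{thm:EKS}, and its vertex is stable by the computation \eqref{eq:stable}. Take it as the core. Lemma~\ref{lm:glue}(2) gives a full-rank tropical cover with no marked legs, as required.

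\subsection{Estimates for data that are not heavy}
From now on $\cD$ is not heavy. Let $w_1\ge\dots\ge w_P$ be the weights of the blocks. We claim that
\[
w_2+\dots+w_{P-1}<3d .
\]
Indeed, $w_2<d$, since otherwise the first two blocks would make $\cD$ heavy. If the sum were at least $3d$, then its shortest initial segment of weight at least $d$ would weigh less than $2d$. The rest would weigh more than $d$, and $\cD$ would again be heavy.

It follows that $w_i<3d/(i-1)$ for $2\le i<P$. It also follows that $3d>P-2$, so $d>(n-10)/9\ge d_0$. By Lemma~\ref{lm:primes} we can write
\[
d=p_1+\dots+p_r,\qquad r\in\{3,4\},
\]
with odd primes $p_j\ge d/5$.

If $\cD$ is balanced, the \emph{special} blocks are the $2r-2$ blocks formed by the last $6r-6$ labels. Otherwise the only special block is the one containing the label $1$. The remaining blocks are \emph{ordinary}. There are at least $K+3R$ of them, and they include all blocks of size one. Rank them by weight, $c_1\ge c_2\ge\cdots$. Then
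\begin{equation}\label{eq:c}
c_1\le v_1+4b,\qquad b\le c_i\le \frac{6d}K\ \text{ for }\ \frac K2<i\le K,\qquad c_i\le5b\ \text{ for }\ i>K .
\end{equation}
Here we used that the labels $2,\dots,K+1$ lie in distinct ordinary blocks, and that all labels beyond $K$ have branching at most $b$. The ordinary blocks of rank $K/2<i\le K$ are called \emph{middle} blocks.

In the two remaining cases every ordinary block goes into a caterpillar, and no other legs are marked. So the number of marked legs will be $\max(0,n-3g)$.

\subsection{Balanced data}
Suppose that $\cD$ is balanced. We need a lemma on fair division.

\begin{lm}\label{lm:divide}
For $c=1,2,3$, let $U^c$ be a non-empty finite multiset of numbers in $[0,M_c]$. Suppose that $u=|U^1|+|U^2|+|U^3|$ is even. Let $r\le4$, and let $\theta_1,\dots,\theta_r>0$ have sum $1$. Then there are decompositions $U^c=U^c_1\sqcup\dots\sqcup U^c_r$ such that
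\begin{enumerate}
\item $u_j=|U^1_j|+|U^2_j|+|U^3_j|$ is even and at most $2\lceil\theta_ju/2\rceil$;
\item $\Sigma U^c_j\le\theta_j\,\Sigma U^c+6M_c$.
\end{enumerate}
\end{lm}

\begin{proof}
Round the numbers $\theta_ju/2$ up or down, preserving their sum, and double them to get the $u_j$. The matrix $(u_j|U^c|/u)$ has integer row and column sums. By total unimodularity, its entries can be rounded up or down to integers $k^c_j$ with the same row and column sums. Then $|k^c_j-\theta_j|U^c||<3$.

Fix $c$. A multiset of numbers in $[0,M_c]$ has a subset of any given size $k$ whose sum is within $M_c$ of $k$ times the mean. To see this, pass from the $k$ smallest elements to the $k$ largest by exchanging one element at a time. Use this to remove subsets of sizes $k^c_1,\dots,k^c_{r-1}$ in turn, and let $U^c_r$ be what is left.

Let $\bar u$ be the mean of $U^c$. By induction, after $j$ removals both the subset just removed and the remainder have sums within $jM_c$ of their sizes times $\bar u$. Hence
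\[
\Sigma U^c_j\le k^c_j\bar u+3M_c\le\theta_j\,\Sigma U^c+6M_c. \qedhere
\]
\end{proof}

\subsubsection*{Step 1: three bins}
Choose three disjoint sets $\mathcal F_1,\mathcal F_2,\mathcal F_3$, each consisting of $R$ ordinary blocks of rank greater than $K$. We claim that the other ordinary blocks can be divided into three \emph{bins} $\mathcal V_1,\mathcal V_2,\mathcal V_3$ with
\begin{equation}\label{eq:bins}
5Rb\le w(\mathcal V_c)\le d-Db .
\end{equation}

Let $\mathcal Q$ be a set of $2D+1$ middle blocks. Then $w(\mathcal Q)\le d/4$ by \eqref{eq:c}. List the blocks to be placed that are not in $\mathcal Q$ by decreasing weight, and after them those in $\mathcal Q$. Put each block in turn into a currently lightest bin. Suppose that a block $I$ is the first to push a bin above $d-Db$. Just before $I$ is placed, every bin weighs more than $d-Db-w(I)$. There are two possibilities.
\begin{itemize}
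\item Suppose that $I\notin\mathcal Q$. Since $w(I)\le v_1+4b\le d-Db$, no bin is empty, so each bin weighs at least $w(I)$. Thus $\mathcal V_1\cup\{I\}$ and $\mathcal V_2\cup\mathcal V_3$ both weigh more than $d-Db$. Adding $D$ blocks of $\mathcal Q$ to each brings both above $d$.
\item Suppose that $I\in\mathcal Q$. Some bin contains at most $D$ blocks of $\mathcal Q$. Its union with $\mathcal Q$ adds $I$ and at least $D$ further middle blocks, so this union weighs more than $d$. Moreover $Db+w(I)\le w(\mathcal Q)$. So the other two bins, with the blocks of $\mathcal Q$ removed, together weigh more than $2d-3w(\mathcal Q)>d$.
\end{itemize}
In both cases the special blocks are omitted, so $\cD$ is heavy. This contradiction proves the upper bound in \eqref{eq:bins}.

The special blocks weigh at most $18b$ in total, and each $\mathcal F_c$ weighs at most $5Rb$. By \eqref{eq:W} and the upper bound, each bin weighs at least $2Db-2-18b-15Rb\ge5Rb$. This proves the claim.

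\subsubsection*{Step 2: three branches}
Divide the $6r-6$ labels of the special blocks into three sets of $2r-2$ helpers, with total branchings $\eta_1,\eta_2,\eta_3$. Put $V_c=w(\mathcal V_c)$ and $F_c=w(\mathcal F_c)$. We fix $c$ and drop it from the notation. Every ordinary block weighs at least as much as the branching of any helper, and there are at most six helpers in each set. Hence
\begin{equation}\label{eq:sizes}
4\le\eta\le6b,\qquad 24\eta\le F\le5Rb\le V .
\end{equation}

Form the caterpillars of $\mathcal V$ and $\mathcal F$. The first has $d-V-1\ge Db-1\ge F+\eta$ non-live outputs. Let $x$ be the sum of the indices of its live output and of its $F$ largest non-live outputs. Then $x\ge2F$. This is clear if these $F$ outputs all have index at least $2$. Otherwise all the remaining outputs have index $1$, and $x=V+F+1\ge 2F$.

So Lemma~\ref{lm:absorb} merges the two caterpillars into a pointed branch with live output $x$. Its non-live outputs have index at most $M=x/F$. Choose a set $J$ of $\eta-r+1$ of them, and let $U$ be the multiset of the others, which is non-empty. Put $Z=x+\Sigma J=d-\Sigma U$. Then
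\begin{equation}\label{eq:Z}
FM=x\le Z\le x+\eta M .
\end{equation}

\subsubsection*{Step 3: the combs}
We have $|U^c|=d-V_c-F_c-\eta_c+r-2$. Each special block weighs $2$ less than the total branching of its labels, so
\[
\sum_c(V_c+F_c+\eta_c)=W+4(r-1).
\]
With \eqref{eq:W} this gives
\[
u=|U^1|+|U^2|+|U^3|=d-r-2\varepsilon .
\]
This number is even, because $d$ is a sum of $r$ odd primes. Apply Lemma~\ref{lm:divide} with $\theta_j=(p_j-1)/(d-r)$. Note that $\theta_j\ge1/6$, since $d\ge30$. As $\theta_ju\le p_j-1$ and $p_j-1$ is even, we get
\begin{equation}\label{eq:uj}
u_j\le p_j-1,\qquad u_j\text{ even}.
\end{equation}

Put $z^c_j=p_j-\Sigma U^c_j$, and drop $c$ again. Then $z_1+\dots+z_r=Z$. By Lemma~\ref{lm:divide}(2), \eqref{eq:sizes} and \eqref{eq:Z},
\[
z_j\ge1+\theta_j(Z-r)-6M\ge(F/6-6)M\ge(4\eta-6)M\ge\eta M+\eta .
\]
In particular $z_j\ge2$, and $z_1+\dots+z_{r-1}=Z-z_r\le x-\eta$. So Lemma~\ref{lm:comb} applies. For each $c$ we obtain a good branch with live outputs $z^c_1,\dots,z^c_r$ and non-live outputs $U^c$.

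\subsubsection*{Step 4: the core}
For each $j$, the three multisets $U^c_j\cup\{z^c_j\}$ are non-trivial partitions of the prime $p_j$. Their total branching is
\[
3p_j-u_j-3=2p_j-2+(p_j-1-u_j).
\]
By \eqref{eq:uj} they form a compatible triple, which is realizable by Theorem~\ref{thm:prime}. Take these $r$ triples as the core. Each core vertex has one live edge from each of the three branches, so it is stable. Lemma~\ref{lm:glue}(2) gives the required cover.

\subsection{Unbalanced data}
Finally suppose that $\cD$ is not balanced. Put $\lambda=\mu_1$ and $\ell=\ell(\lambda)$, so that $\ell<Cb$. The other two labels of the special block are the helpers. Their total branching $\eta$ satisfies $2\le\eta\le2b$, and the special block weighs $d-\ell+\eta-2$.

Choose $9C$ middle blocks. Let $\mathcal A$ consist of the $C$ lightest of them and $\mathcal F$ of the other $8C$. Let $\mathcal V$ be the set of all remaining ordinary blocks. Write $a$, $F$ and $V$ for the weights of these three sets. By \eqref{eq:c},
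\[
a\ge Cb>\ell,\qquad a\ge\eta,\qquad 8a\le F\le d/4 .
\]
The special block and $\mathcal A$ together weigh at least $d$. The last ordinary block lies in $\mathcal V$ and weighs at most $a$. As $\cD$ is not heavy, the set $\mathcal V\cup\mathcal F$ with this block removed weighs less than $d$. Hence
\[
d-V>F-a\ge7a .
\]
So all three sets have caterpillars. Let $\kappa$ be the output of the caterpillar of $\mathcal A$; it has $v(\kappa)=a$.

Put $j=F-2\varepsilon$. Equation \eqref{eq:W} reads $(d-\ell+\eta-2)+a+F+V=2d-2+2\varepsilon$, which we rewrite as
\[
d-V-1=j+(\eta-1)+(a-\ell).
\]
The left side is the number of non-live outputs of the caterpillar of $\mathcal V$. Since $d-V>7a$ and $\eta\le a$, we have $j>5a$. Let $J$ be the $j$ largest of these outputs. The remaining ones number $(\eta-1)+(a-\ell)\le2a$, and the largest of them has index $M\le d/j<d/(5a)$. So $J$ and the live output have total index
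\[
x\ge d-2aM\ge3d/5\ge2F .
\]
Since $j\le F$ and $j\equiv F\pmod 2$, Lemma~\ref{lm:absorb} merges the caterpillars of $\mathcal V$ and $\mathcal F$ into a pointed branch with live output $x$.

As $x\ge\eta+1$, we can apply Lemma~\ref{lm:comb} to this branch, with $r=2$, with $z_1=1$, and with any $\eta-1$ of its non-live outputs. We get a good branch whose output partition $\beta$ has two live parts, one of them equal to $1$, and $a-\ell$ non-live parts. All parts of $\beta$ but one are at most $M$. Moreover $\ell(\lambda)+\ell(\beta)=a+2$ and $4aM\le d$. By Lemma~\ref{lm:faces}, the triple $(\lambda,\kappa,\beta)$ is realizable.

Use this triple to close up the unmarked bare branch on the label $1$, the caterpillar of $\mathcal A$, and the branch just constructed. The single core vertex has three live edges, so Lemma~\ref{lm:glue}(2) gives the required cover.

Every datum is heavy or falls under one of the last two cases. This proves Theorem~\ref{thm:tropical}, and with it Theorem~\ref{thm:main} and Corollary~\ref{cor:general}. \qed

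\end{document}
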